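\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm, right=3cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb,bm}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\bs}{\backslash}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand\mtrx[1]{\begin{pmatrix} #1 \end{pmatrix}}
\newcommand\IP[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Subconvexity for twists of small conductor via Poincar\'e series}
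\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L$-function of an arbitrary cusp form on $\GL(n)$ over $\Qq$ satisfies a subconvex bound, in the full analytic conductor, once it is twisted by a character whose conductor is smooth, coprime to the level, and at least an arbitrarily small power of the conductor of the form. For general moduli, including primes, the same holds for almost every value of that power. The proof uses a Poincar\'e series with thin support on a group of much larger rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over $\Qq$, with analytic conductor $C(\pi)$. The subconvexity problem asks for an estimate
$$
L(\tfrac12,\pi)\ll C(\pi)^{\frac14-\delta}
$$
with some $\delta>0$. It is solved for $n=1$ \cite{HB} and for $n=2$ \cite{MV}. For general $\pi$ and $n$, Soundararajan and Thorner \cite{ST} saved a small power of $\log C(\pi)$.

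The power savings in arbitrary rank are recent, and they impose a condition at every place that contributes substantially to the conductor. Nelson \cite{Nel} showed that
$$
L(\tfrac12,\pi)\ll C(\pi_{\mathrm{fin}})^{\frac12}\,C(\pi_\infty)^{\frac14-\delta}
$$
when all archimedean parameters have the same size, and raised the question of lowering the exponent $\frac12$ to the convexity exponent. Hu and Nelson \cite{HN25} treated the level aspect, assuming uniform growth of the parameters at each place of large conductor.

Character twists give a basic test of this restriction. Let $\chi$ be a primitive Dirichlet character of conductor $r>1$ coprime to the level of $\pi$, and put
\begin{equation}\label{ratio}
\vartheta:=\frac{\log C(\pi)}{\log r},\qquad\text{so that}\qquad C(\pi\otimes\chi)\asymp r^{n+\vartheta}.
\end{equation}
For $n=3$ and fixed $\pi$, subconvexity in $r$ was established in \cite{Blo,Mun,HoN}; see \cite{Berta} for number fields. A bound of this type, made polynomial in $C(\pi)$, stays subconvex for small $\vartheta$. When $\vartheta$ is large, almost all of the conductor comes from $\pi$, about whose ramification nothing is assumed.

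In this article we solve the problem for all $n$ and all $\vartheta$ when $r$ has no large prime factor. For $n=1$, moduli of this kind are familiar from the work of Graham and Ringrose \cite{GR}. For arbitrary $r$ our result is not complete, because it omits a set of ratios $\vartheta$ of measure zero. We know of no earlier power saving for $n\geq3$, general $\pi$ and large $\vartheta$. We have not tried to optimize exponents.

\subsection{Statement of results}

Let $\sigma$ be an isobaric sum of unitary cuspidal representations over $\Qq$, of total degree $n$. Write $C(\sigma)=C(\sigma_{\mathrm{fin}})C(\sigma_\infty)$, where $C(\sigma_\infty)=\prod_j(1+|\mu_j|)$ if $L(s,\sigma_\infty)=\prod_j\Gamma_\Rr(s+\mu_j)$. Given $q\geq 2$, we say that $\sigma$ is \emph{ramified modulo} $q$ if, for each $p^e\,\|\,q$, we have $\sigma_p=\chi_1\boxplus\cdots\boxplus\chi_n$ and one of the following holds:
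\begin{itemize}
\item[(a)] every $\chi_i$ has conductor $p^e$;
\item[(b)] every $\chi_i$ has conductor divisible by $p^{2e}$.
\end{itemize}
There is no condition at the remaining places, finite or infinite.

\begin{thm}\label{main}
Let $N\geq n+3$. There is $\delta_N>0$ with the following property. If $\sigma$ is ramified modulo $q$ and
\begin{equation}\label{window}
q^{N-1}\leq C(\sigma)\leq q^{N-1+\frac1{2N+4}},
\end{equation}
then
$$
L(\tfrac12,\sigma)\ll_{N,\eps}C(\sigma)^{\frac14+\eps}\left(\frac{C(\sigma)}{q^{N-1}}\right)^{-\delta_N}.
$$
\end{thm}

The integer $N$ is at our disposal, so $q$ can be an arbitrarily small power of $C(\sigma)$.

\subsection*{Twists by Dirichlet characters}

In the next two statements $\pi$ is any unitary cuspidal representation of $\GL(n)$ over $\Qq$, and $\chi$, $r$, $\vartheta$ are as in \eqref{ratio}. Other points of the critical line are included by replacing $\pi$ with $\pi\otimes|\det|^{it}$.

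\begin{cor}\label{smooth}
For all $n$ and $\vartheta_0>0$ there is $\delta>0$ such that, if $C(\pi)\leq r^{\vartheta_0}$ and no prime factor of $r$ exceeds $r^\delta$, then
\begin{equation}\label{goal}
L(\tfrac12,\pi\otimes\chi)\ll\big(C(\pi)r^n\big)^{\frac14-\delta}.
\end{equation}
The implied constant depends only on $n$ and $\vartheta_0$.
\end{cor}

This covers smooth squarefree moduli as well as high powers of a prime.

\begin{cor}\label{general}
For each $n$ there is an open set $\Theta_n\subset(0,\infty)$, whose complement has measure zero, such that \eqref{goal} holds for all moduli $r$ as long as $\vartheta$ lies in a compact subset of $\Theta_n$. Here $\delta>0$ and the implied constant depend only on $n$ and that subset.
\end{cor}

We realize $L(\frac12,\sigma)^N$ as the inner product, over the mirabolic subgroup of $\GL(N)$, of a wave packet of Eisenstein series with a Poincar\'e series $\Psi$ built from $\sigma$. The Cauchy--Schwarz inequality then returns the convexity bound. However, $\Psi$ has a second expansion, which comes from the automorphy of $\sigma$ and Poisson summation, and which shows that its support is thin. An uncertainty principle for $\GL_N(\Zz/q\Zz)$ prevents the wave packet from concentrating there. No amplifier is used.

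The use of minimal parabolic wave packets to produce a power of a standard $L$-function is taken from Nelson \cite{Nel}, as is the control of their mass in the cusp by a mirabolic Rankin--Selberg integral. In his work they live on the smaller of the two groups, and here on the larger. Our local vectors are Howe vectors (see \cite{Bar}), and removing degenerate Fourier terms by a local condition is a device of Cogdell and Piatetski-Shapiro \cite{CPS}. Lemma \ref{angle} plays the part of the transversality estimates of \cite{Nel,HN23}.

\subsection*{Plan of the paper}
Sections \ref{notations} and \ref{preliminaries} fix notation and introduce the wave packet. Section \ref{abstract} proves the uncertainty principle, and involves no automorphic forms. The local components of $\Psi$ are constructed in Section \ref{local}, and its two expansions are exploited in Section \ref{poincare}. Section \ref{degenerate} bounds the wave packet in the cusp. The theorem and its corollaries are proved in Section \ref{conclusion}.

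\section{Notations}\label{notations}

Until \S\ref{corollaries} we keep the hypotheses of Theorem \ref{main} and write
$$
C:=C(\sigma)=q^{N-1}Y^2,\qquad R:=C(\sigma_{\mathrm{fin}})/q^n,\qquad M:=N-n,\qquad Q:=q^{N(N-1)/2}.
$$
Thus $R$ is an integer, $M\geq3$, and
\begin{equation}\label{sizes}
1\leq Y^{N+2}\leq q^{1/4},\qquad QY^N=C^{N/2}.
\end{equation}
Implied constants depend only on $N$ and $\eps$. The value of $\eps>0$ may change from line to line, and exponents written $O(1)$ depend only on $N$.

\subsection*{Groups}
Let $G_d=\GL_d$, embedded in larger groups as the upper left block. Its upper triangular, unipotent upper triangular and mirabolic subgroups are $B_d$, $U_d$ and $P_d$, and $\delta_d$ is the modulus character of $B_d$. The $e_i$ are the standard row vectors, so $P_d$ is the stabilizer of $e_d$. For a column vector $x$ of length $d$ we put $u(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)\in P_{d+1}$. We omit the index when $d=N$, and we let $S:=UG_n\subset P$.

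We use the standard character $\psi$ of $\Qq\bs\Aa$ and set $\psi(u)=\psi(\sum_iu_{i,i+1})$ on $U_d$. For $p\mid q$, let $K(q)\subset J\subset G_d(\Zz_p)$ be the preimages of $1$ and of $U_d$ under reduction modulo $q$. Define
$$
\theta(k):=\psi\Big(q^{-1}\sum_ik_{i,i+1}\Big)\quad(k\in J),\qquad t_d:=\diag(q^{-d},\ldots,q^{-1}).
$$
The characters $\theta$ combine to a character of $U(\Zz/q\Zz)$, also called $\theta$. Let $b_d$ be the function on $G_d(\Qq_p)$ supported on $U_dt_dJ$ with $b_d(ut_dk)=\psi(u)\theta(k)$.

\subsection*{Measures and lattices}
On $P_d$ we use right Haar measure. At finite places, groups of integral points have volume one. Put $[P]=P(\Qq)\bs P(\Aa)$, $\Gamma=G(\Zz)$ and $G^1=\{g\in G(\Rr):|\det g|=1\}$. If $F\geq0$ is a function on $P(\Zz)\bs G(\Rr)/\Rr^\times O(N)$, then
\begin{equation}\label{unfold}
\int_{P(\Zz)\bs P(\Rr)}F(g)\,\d g\asymp\int_{\Gamma\bs G^1}\sum_{\gamma\in P(\Zz)\bs\Gamma}\frac{F(\gamma g)}{|e_N\gamma g|^N}\,\d g.
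\end{equation}
The map $\gamma\mapsto\xi=e_N\gamma$ identifies $P(\Zz)\bs\Gamma$ with the primitive row vectors. For $g\in G^1$, let $\hgt(g)\gg1$ be the reciprocal of the length of a shortest non-zero vector in $\Zz^Ng$.

\section{Preliminaries on automorphic representations}\label{preliminaries}

\subsection{Fourier expansion along the mirabolic subgroup}

For $0\leq j<d$, let $U^{(j)}\subset U_d$ consist of the matrices whose first $j$ columns are those of the identity, and let $\psi_j(u)=\psi(\sum_{i>j}u_{i,i+1})$. For a smooth function $\phi$ on $P_d(\Qq)\bs P_d(\Aa)$, let $\phi^{(j)}$ be its Fourier coefficient along $(U^{(j)},\psi_j)$. Expanding one column at a time gives
\begin{equation}\label{fourier}
\phi(g)=\sum_{j=0}^{d-1}\ \sum_{\gamma\in(G_jU^{(j)})(\Qq)\bs P_d(\Qq)}\phi^{(j)}(\gamma g)
\end{equation}
and, for real $z$,
\begin{equation}\label{parseval}
\int_{P_d(\Qq)\bs P_d(\Aa)}|\phi|^2|\det|^z=\sum_{j=0}^{d-1}\int_{G_j(\Qq)U^{(j)}(\Aa)\bs P_d(\Aa)}|\phi^{(j)}|^2|\det|^z.
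\end{equation}
Here $\phi^{(0)}$ is the Whittaker function. We call the other terms \emph{degenerate}.

\begin{lem}\label{howe}
Let $p\mid q$, and let $F:P_d(\Qq_p)\to\Cc$ satisfy $F(ugk)=\psi_j(u)F(g)\theta(k)$ for $u\in U^{(j)}$ and $k\in J\cap P_d$. If $j\geq1$, then $F=0$. If $j=0$, then $F|_{G_{d-1}}$ is a multiple of $b_{d-1}$.
\end{lem}

\begin{proof}
Suppose that $F(h)\neq0$ with $h\in G_{d-1}$, and take $k=u(x)$ with $x\in\Zz_p^{d-1}$. If $j=d-1$, we find $\psi(x_{d-1}/q)=1$ for all $x$, which is absurd. Otherwise we find $e_{d-1}h\in q^{-1}e_{d-1}+\Zz_p^{d-1}$, that is, $h\in q^{-1}P_{d-1}K(q)$. Now apply induction to the function $g\mapsto F(\diag(q^{-1}g,1))$ on $P_{d-1}$.
\end{proof}

\subsection{The representation $\sigma$}

Each $\sigma_v$ is irreducible, unitary and generic, with Whittaker model $\mc W(\sigma_v)$. For finite $v$, restriction to $P_n$ is injective on $\mc W(\sigma_v)$ \cite{Ber}. The leading Taylor coefficient of an Eisenstein series embeds $\sigma$ in the space of automorphic forms. The Whittaker coefficient does not vanish on the image. Otherwise, by \eqref{fourier} and Lemma \ref{howe}, a form that is a $(J\cap P_n,\theta)$-eigenvector at some $p\mid q$ would vanish whenever $g_p\in P_n(\Qq_p)$, and hence everywhere, because $G_n(\Qq)$ is dense in $G_n(\Qq_p)$. We write $\varphi_W$ for the form with Whittaker function $W$.

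Write $L(s,\sigma_p)=\prod_{i\leq n}(1-\alpha_{p,i}p^{-s})^{-1}$. The local exponents of $\sigma$ have real part at most $\frac12-\frac1{n^2+1}$ in absolute value \cite{MS}, and each cuspidal constituent $\pi$ satisfies $L(1+\eps,\pi\times\tilde\pi)\ll C(\pi)^\eps$ \cite{Li}. Applying Cauchy--Schwarz over the constituents, we get
\begin{equation}\label{RS}
\prod_p\sum_\mu\frac{|s_\mu(\alpha_p)|^2}{p^{(1+\eps)|\mu|}}
=\exp\sum_{p}\sum_{k\geq1}\frac{|\sum_i\alpha_{p,i}^k|^2}{kp^{k(1+\eps)}}\ll C^\eps,
\end{equation}
where the $s_\mu$ are Schur polynomials. Every constituent is ramified, so the function
$$
\Lambda(s):=C^{(s-1)/2}L(s,\tilde\sigma)
$$
is entire. The convexity bound reads
\begin{equation}\label{convexity}
\Lambda(s)\ll C^\eps(1+|s|)^n\qquad(0\leq\Ree s\leq1).
\end{equation}

\subsection{Induced representations and Eisenstein series}\label{eisenstein}

Let $p\mid q$, and let $\chi$ be a character of the diagonal torus of $G_d(\Qq_p)$ whose components have conductor dividing $q$. The representation induced from $\chi$ contains the \emph{Howe vector} $f$. It is supported on $B_dw_0J$, where $w_0$ is the long Weyl element, and $f(bw_0k)=(\delta_d^{1/2}\chi)(b)\theta(k)$. A change of variables shows that its Jacquet integral at $a=\diag(t_{d-1},1)$ is
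\begin{equation}\label{jacquet}
\int_{U_d(\Qq_p)}f(w_0ua)\overline{\psi(u)}\,\d u=\delta_d^{1/2}(a)\,\chi(w_0aw_0).
\end{equation}
By Lemma \ref{howe}, this determines the Whittaker function of $f$ on $P_d$.

Up to scalars, $f$ is the only $(J,\theta)$-eigenvector. Indeed, a point outside $B_dw_0J$ is represented by some $x\in G_d(\Zz_p)$ with $x\equiv wu_0\pmod p$, where $w\neq w_0$ and $u_0\in U_d(\Zz_p)$. Choose a simple root $\alpha$ with $w\alpha>0$, and put $u=u_0^{-1}(1+\frac qpE_\alpha)u_0$. Then $xux^{-1}\in U_dK(q)$ while $\theta(u)\neq1$, so every eigenvector vanishes at $x$.

From now on $d=N$, and $f$ is the product of the Howe vectors at $p\mid q$ for unramified $\chi$. It is a function of norm at most one on $B(\Zz/q\Zz)\bs G(\Zz/q\Zz)$, with the probability measure. Its translates span a unitary representation $\rho$ of $G(\Zz/q\Zz)$ with trivial central character, and
\begin{equation}\label{dimension}
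\dim\rho\ll Q^{1+\eps},\qquad Q^{1-\eps}\ll Q':=[P(\Zz/q\Zz):U(\Zz/q\Zz)]\leq Q.
\end{equation}

Let $\lambda\in\Cc^N$ have sum zero, and write $\lambda_{ij}=\lambda_i-\lambda_j$. For $v\in\rho$, let $v_\lambda$ be the flat section of $|\cdot|^{\lambda_1}\boxplus\cdots\boxplus|\cdot|^{\lambda_N}$ that equals $v$ at $q$ and is normalized spherical elsewhere. Let $E(\lambda,v)$ be its Eisenstein series. Let $\zeta^*$ be the completed zeta function and $\zeta_q(s)=\prod_{p\mid q}(1-p^{-s})^{-1}$. We set
$$
c_0(\lambda):=q^{-\sum_ii\lambda_i}\prod_{i<j}\frac{\zeta^*(1+\lambda_{ij})}{\zeta_q(1+\lambda_{ij})}.
$$
By \eqref{jacquet} and the Casselman--Shalika formula, the Whittaker function of $c_0(\lambda)E(\lambda,f)$ on $P(\Aa)$ is
\begin{equation}\label{whittaker}
W_\lambda\cdot\prod_{p\nmid q}W_{\lambda,p}\cdot\prod_{p\mid q}\omega_p,\qquad\text{where}\quad
\omega_p(u(x)h):=\delta^{1/2}(a)\psi(x_{N-1})b_{N-1}(h).
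\end{equation}
Here $W_{\lambda,p}$ is normalized spherical and $W_\lambda$ is the completed spherical Whittaker function at infinity. The product is symmetric in $\lambda$. By uniqueness of the Howe vector, the intertwining operator $\mc M(w,\lambda)$ sends $f_\lambda$ to a multiple of $f_{w\lambda}$. Comparing Whittaker functions in the functional equation of $E$, and then translating, gives
\begin{equation}\label{intertwine}
c_0(\lambda)\mc M(w,\lambda)v_\lambda=c_0(w\lambda)v_{w\lambda}\qquad(v\in\rho).
\end{equation}

We need the symmetric functions
$$
A(\lambda):=e^{\sum_i\lambda_i^2}\prod_{i\neq j}\lambda_{ij}(1+\lambda_{ij}),\qquad A_q(\lambda):=\prod_{i\neq j}\zeta_q(1+\lambda_{ij}).
$$
Given $t\in\Rr_{>0}^N$, put $T:=\prod_i\max(t_i,t_i^{-1})$ and $A_t(\lambda):=A(\lambda)\sum_wt^{w\lambda}$. Our wave packet is
\begin{equation}\label{packet}
\phi_v:=\int_{\Ree\lambda=0}A_t(\lambda)A_q(\lambda)c_0(\lambda)E(\lambda,v)\,\d\lambda.
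\end{equation}
Define $\bm\phi:G(\Rr)\to\rho$ by $\phi_v(g)=\IP{v,\bm\phi(g)}$. It is right invariant under $\Rr^\times O(N)$, and $\bm\phi(\gamma g)=\rho(\gamma)\bm\phi(g)$ for $\gamma\in\Gamma$.

\section{An abstract inequality}\label{abstract}

In this section $G$, $P$ and $U$ denote groups of points over $\Zz/q\Zz$. We use only that $\rho$ is unitary with trivial central character and that $f$ is a $(U,\theta)$-eigenvector.

The function $\IP{\rho(k)f,f}$ on $P$ transforms by $\theta$ on both sides. The induction of Lemma \ref{howe} shows that it is supported on $U$. Hence, for a primitive row vector $\xi\in\Zz^N$,
\begin{equation}\label{orthogonal}
\text{the lines }\ \Cc\rho(k)f,\quad k\in\{k\in G:\xi k=e_N\}/U,\ \text{ are pairwise orthogonal.}
\end{equation}

Call a column vector $\varpi$ modulo $q$ \emph{admissible} if, modulo each $p^e\,\|\,q$, it is a unit multiple of $e_j^{\mathsf T}$ for some $j=j(p)\leq N-2$. For a column vector $\eta\in\Zz^N$ with $\xi\eta=0$, put
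$$
\mc V(\xi,\eta,\varpi):=\operatorname{span}\{\rho(k)f:\ \xi k=e_N,\ k^{-1}\eta\in U\varpi\}.
$$
The orbits $Uz\varpi$, for $z\in(\Zz/q\Zz)^\times$, are disjoint. So the spaces $\mc V(\xi,\eta,z\varpi)$ are pairwise orthogonal.

\begin{lem}\label{angle}
Let $v\in\mc V(\xi,\eta,\varpi)$ and $v'\in\mc V(\xi',\eta',\varpi)$ be unit vectors. If the integer $\kappa:=(\xi\eta')(\xi'\eta)$ is not zero, then
$$
\IP{v,v'}\ll|\kappa|^{1/4}q^{-1/4+\eps}.
$$
\end{lem}

\begin{proof}
The matrices $E=\eta\xi$ and $F=\eta'\xi'$ satisfy $E^2=F^2=0$, $EFE=\kappa E$ and $FEF=\kappa F$. If $\xi k=e_N$ and $k^{-1}\eta\in U\varpi$, then
$$
(1+xE)k=k\big(1+x(k^{-1}\eta)e_N\big).
$$
The last factor lies in the kernel of $\theta$, because the last two entries of $k^{-1}\eta$ vanish. Thus $v$ is fixed by all $1+xE$, and likewise $v'$ by all $1+yF$. Projecting $v$ onto the invariants of the latter group, we get
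\begin{equation}\label{project}
|\IP{v,v'}|^2\leq\frac1q\sum_{y\bmod q}m(y),\qquad m(y):=\IP{\rho(1+yF)v,v}.
\end{equation}

When $z=1+\kappa xy$ is a unit, a direct multiplication gives
\begin{equation}\label{commute}
(1+xE)(1+yF)=(1+\tfrac yzF)\,\tau\,(1+\tfrac xzE),\qquad\tau:=1+xyEF-\tfrac{xy}zFE.
\end{equation}
We have $\xi\tau=z^{-1}\xi$ and $\tau\eta=z\eta$. Considering $k\mapsto z\tau k$, we see that $\rho(\tau)v\in\mc V(\xi,\eta,z^{-2}\varpi)$.

Fix $y_0$, let $d=(\kappa y_0,q)$, and let $Z_d$ be the group of units $z\equiv1\pmod d$. For $z\in Z_d$, choose $x$ with $z^{-1}=1-\kappa xy_0$ and put $y=zy_0$. Then $1+\kappa xy=z$, and \eqref{commute} gives
$$
m(zy_0)=\IP{\rho(\tau)v,\rho(1-y_0F)v}.
$$
The second vector does not depend on $z$, and $z\mapsto z^2$ has fibres of size $O(q^\eps)$. Bessel's inequality therefore yields $\sum_{z\in Z_d}|m(zy_0)|^2\ll q^\eps$. There are at most $|\kappa|q/d$ values of $y_0$ with a given $d$, they form a $Z_d$-stable set, and $|Z_d|\gg q^{1-\eps}/d$. Summing over $y_0$ and $d$ gives $\sum_y|m(y)|^2\ll|\kappa|q^\eps$. We conclude by Cauchy--Schwarz in \eqref{project}.
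\end{proof}

\begin{prop}\label{uncertainty}
Let $\varpi$ be admissible, $g\in G^1$ and $Z\geq1$. For primitive $\xi$, let $\Pi_\xi=\Pi_\xi(g)$ be the orthogonal projection onto the sum of the spaces $\mc V(\xi,\eta,\varpi)$ with $\xi\eta=0$ and $|g^{-1}\eta|\leq Z$. Then, for all $v\in\rho$,
$$
\sum_{|\xi g|\leq Z}\|\Pi_\xi v\|^2\ll\hgt(g)^NZ^N\Big(Z^{-\frac1{N-1}}+Z^{N+1}q^{-\frac14+\eps}\Big)\|v\|^2.
$$
\end{prop}

\begin{proof}
Let $\|v\|=1$, let $\Sigma$ be the left-hand side, and put $H=\hgt(g)$. The successive minima of $\Zz^Ng$ lie between $H^{-1}$ and $O(H^{N-1})$, and the largest is $\gg1$. So there are $O(H^{N-1}Z^N)$ vectors $\xi$, which suffices if $H^{N-1}>Z$.

Suppose now that $H^{N-1}\leq Z$. Then all minima of the lattice and of its dual are $O(Z)$. There are $O(Z^N)$ vectors $\xi$ and $O(Z^N)$ vectors $\eta$, and any hyperplane contains $O(H^{N-1}Z^{N-1})$ of the $\xi$.

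Assign each line \eqref{orthogonal} in the image of $\Pi_\xi$ to one $\eta$ whose space contains it; this $\eta$ is non-zero. We obtain an orthogonal decomposition $\Pi_\xi v=\sum_\eta v_{\xi,\eta}$ with $v_{\xi,\eta}\in\mc V(\xi,\eta,\varpi)$. Given $\xi'$, write $\Pi_\xi v=x_{\xi\xi'}+y_{\xi\xi'}$, where $x_{\xi\xi'}$ collects the terms with $\xi'\eta=0$. Then
$$
\Sigma^2\leq\Big\|\sum_\xi\Pi_\xi v\Big\|^2
=\sum_{\xi,\xi'}\Big(\IP{x_{\xi\xi'},\Pi_{\xi'}v}+\IP{y_{\xi\xi'},x_{\xi'\xi}}+\IP{y_{\xi\xi'},y_{\xi'\xi}}\Big).
$$
The hyperplane count gives $\sum_{\xi,\xi'}\|x_{\xi\xi'}\|^2\ll H^{N-1}Z^{N-1}\Sigma$. By Cauchy--Schwarz, the first two terms therefore contribute $O(H^{(N-1)/2}Z^{N-1/2}\Sigma)$.

In the third term every pair $\eta,\eta'$ has $0<|\kappa|\leq Z^4$. Moreover $\sum_{\xi,\eta}\|v_{\xi,\eta}\|\ll Z^N\Sigma^{1/2}$. By Lemma \ref{angle}, this term contributes $O(Z^{2N+1}q^{-1/4+\eps}\Sigma)$. Dividing by $\Sigma$ completes the proof.
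\end{proof}

\section{Local computations}\label{local}

We say that a Schwartz function $\Phi$ on $\Qq_v^n$ has \emph{spectrum} in a set $\mc E$ of column vectors if $\Phi(y)=\int F(x)\psi(yx)\,\d x$ with $F$ supported in $\mc E$. At every place $v$ we construct a function $w_v$ on $G_n(\Qq_v)$ that is a finite sum of terms
\begin{equation}\label{pure}
W(h)\Phi(e_nh),\qquad W\in\mc W(\sigma_v),\quad\Phi\text{ with spectrum in }\mc E_v,
\end{equation}
for a suitable set $\mc E_v$. We extend it to $S(\Qq_v)$ by
$$
\omega_v^0(uh):=\psi(u)|\det h|^{M/2}w_v(h),
$$
and then pass to a function $\omega_v$ on $P(\Qq_v)$.

\subsection{Non-archimedean case I: $p\nmid q$}

Let $w_p$ be left $(U_n,\psi)$-equivariant and right $G_n(\Zz_p)$-invariant. On the torus, let $w_p(p^\mu)=\delta_n^{1/2}(p^\mu)s_\mu(\alpha_p)$ if $\mu_1\geq\cdots\geq\mu_n\geq0$, and let it vanish otherwise. We claim that \eqref{pure} holds with
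\begin{equation}\label{E1}
\mc E_p=R^{-1}\Zz_p^n.
\end{equation}
If $\sigma_p$ is unramified, take $W$ spherical and $\Phi=\mathbf 1_{\Zz_p^n}$. Otherwise let $W$ be the newvector \cite{JPSS81}. It is fixed by the elements of $G_n(\Zz_p)$ with last row $\equiv e_n\pmod R$. It agrees with $w_p$ on $P_n$ by \cite{Mat,Miy}, and one of the $\alpha_{p,i}$ is zero. For each primitive row $y$ modulo $R\Zz_p$, choose $k_y\in G_n(\Zz_p)$ with last row $y$. Then
$$
w_p(h)=\sum_yW(hk_y^{-1})\,\mathbf 1_{y+R\Zz_p^n}(e_nh),
$$
which proves the claim.

Let $\omega_p$ be supported on $S(\Qq_p)P(\Zz_p)$, with $\omega_p(sk)=\omega_p^0(s)$. Its value at $p^\mu$ is $\delta^{1/2}(p^\mu)s_\mu(\alpha_p)$. Since $\delta/\delta_{N-1}=|\det|$, the Iwasawa decomposition and Cauchy's identity give, for $\Ree\lambda=0$ and $\Ree z>0$,
\begin{equation}\label{unramified}
\begin{aligned}
\int_{U\bs P}W_{\lambda,p}\,\overline{\omega_p}\,|\det|^z&=\prod_{i=1}^NL(1+z+\lambda_i,\tilde\sigma_p),\\
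\int_{U\bs P}|\omega_p|^2|\det|^z&=\sum_\mu|s_\mu(\alpha_p)|^2p^{-(1+z)|\mu|}.
\end{aligned}
\end{equation}

\subsection{Non-archimedean case II: $p\mid q$}

Here $\omega_p$ is the function in \eqref{whittaker}, so that
\begin{equation}\label{atq}
\prod_{p\mid q}\int_{U\bs P}|\omega_p|^2|\det|^z=Q^{1+z}/Q'.
\end{equation}
We take $w_p=b_n$. The matrix $a':=\diag(q^{1-M}I_{n+1},q^{2-M},\ldots,q^{-1},1)$ commutes with $G_{n+1}$, and $a=t_na'$. It follows that $\omega_p$ is supported on $S(\Qq_p)a'(J\cap P)$, and that $\omega_p(sa'k)$ is a constant multiple of $\omega_p^0(s)\theta(k)$.

\begin{prop}\label{ramified}
The function $b_n$ is a finite sum of terms \eqref{pure}, with
$$
\mc E_p=\Zz_p^n\ \text{ in case \textup{(a)}},\qquad
\mc E_p=R^{-1}(c\,e_1^{\mathsf T}+q\Zz_p^n)\ \text{ in case \textup{(b)}},
$$
for some $c\in\Zz_p^\times$. In each term $\Phi(0)=0$, and whenever $\Phi(e_nh)\neq0$, the vector $\sigma_p(h)W$ is a $P_n(\Qq_p)$-translate of a $(J\cap P_n,\theta)$-eigenvector.
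\end{prop}

\begin{proof}
In case (a), let $W$ be the Whittaker function of the Howe vector in $\sigma_p$. By \eqref{jacquet} and Lemma \ref{howe}, $b_n(h)$ is a multiple of $W(h)\mathbf 1_{q^{-1}e_n+\Zz_p^n}(e_nh)$, and all assertions follow.

In case (b), let $c_i$ be the conductor of $\chi_i$ and put $R_n=\prod_{i\leq n}(c_i/q)$, which is $R$ up to a unit. Let $\kappa_y$ be the identity matrix with its last row replaced by $y$. We prove the proposition by induction on $n$, together with the following statement: there are $W\in\mc W(\sigma_p)$ and a unit $c$ such that
\begin{equation}\label{eigen}
W|_{G_{n-1}}=b_{n-1},\qquad
\sigma_p(\kappa_y)W=\psi\Big(\frac{c\,(y-e_n)e_1^{\mathsf T}}{qR_n}\Big)W\quad(y\in e_n+R_n\Zz_p^n).
\end{equation}
Since $q^2$ divides $c_i$ in $\Zz_p$, there are units $\beta_i$ with $\chi_i(1+x)=\psi(\beta_ix/c_i)$ for $x\in(c_i/q)\Zz_p$. This is \eqref{eigen} for $n=1$.

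We first deduce the proposition from \eqref{eigen}. Let $\Phi$ be supported on $e_n+R_n\Zz_p^n$ and equal there to the inverse of the character in \eqref{eigen}. As $t_n=q^{-1}\diag(t_{n-1},1)$ and $b_n$ is right $K(q)$-invariant, $b_n(h)$ is a multiple of
$$
\sum_{y\in(e_n+q\Zz_p^n)/R_n\Zz_p^n}W(h\kappa_y^{-1})\,\Phi(qe_nh\kappa_y^{-1}).
$$
The function $\Phi(q\,\cdot)$ has spectrum in $R_n^{-1}(-c\,e_1^{\mathsf T}+q\Zz_p^n)$, a set preserved by $K(q)$. The last assertion of the proposition holds because restriction to $P_n$ is injective.

Now let $n\geq2$, and assume the proposition for $\sigma'=\chi_1\boxplus\cdots\boxplus\chi_{n-1}$. Thus
$$
b_{n-1}(h)=\int F(x)(h)\,\psi(e_{n-1}hx)\,\d x,
$$
where $F:\Qq_p^{n-1}\to\mc W(\sigma')$ is locally constant and supported in $R_{n-1}^{-1}(c'e_1^{\mathsf T}+q\Zz_p^{n-1})$. After averaging, we may assume that $\sigma'(k)F(k^{-1}x)=F(x)$ for $k\in K(q)$.

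Realize $\sigma_p$ as induced from $\sigma'\otimes\chi_n$ along the lower triangular parabolic subgroup. Let $\mathsf f$ be the section supported in the open cell with $\mathsf f(u(x))=F(-x)$. Its Jacquet integral $\int\mathsf f(u(x)g)(1)\psi(-x_{n-1})\,\d x$ restricts on $G_{n-1}$ to $|\det|^{1/2}b_{n-1}$, a multiple of $b_{n-1}$.

Let $y=(y',d)\in e_n+R_n\Zz_p^n$ and $x\in R_{n-1}^{-1}\Zz_p^{n-1}$. Then $m:=1+xy'$ lies in $K(q)$, and
$$
u(x)\kappa_y=\mtrx{m&0\\y'&d/(1+y'x)}u(dm^{-1}x).
$$
In particular, $\kappa_y$ permutes the cosets represented by these $u(x)$. Every $\chi_i$ is trivial on $d$, because $c_i\mid R_n$ when $n\geq2$. The invariance of $F$ under $md^{-1}\in K(q)$ now gives
$$
\mathsf f(u(x)\kappa_y)=\chi_n(1+y'x)^{-1}\mathsf f(u(x))=\psi\Big(\frac{\beta_nc'y_1}{qR_n}\Big)\mathsf f(u(x)).
$$
This proves \eqref{eigen} for $\sigma_p$.
\end{proof}

\subsection{The archimedean case}

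Let $\mc H_d=L^2(U_d(\Rr)\bs P_d(\Rr),\psi)$, an irreducible representation of $P_d(\Rr)$. We extend $W_\nu$ to all $\nu\in\Cc^N$ by twisting with powers of $|\det|$. Stade's integral formula \cite{Sta} gives $|W_\nu|\leq|W_{\Ree\nu}|$. By the usual estimates for Whittaker functions, $\nu\mapsto W_\nu\in\mc H_N$ is therefore holomorphic for $\Ree\nu_i>-\frac12$, and bounded when $\Ree\nu$ stays in a compact part of this region. Let $W_*$ correspond to $\nu=(-\frac14,\ldots,-\frac14)$.

\begin{prop}\label{archimedean}
There are $w_\infty$ as in \eqref{pure}, with $\mc E_\infty$ a ball of radius $O(C(\sigma_\infty))$ about the origin, and $\beta\in C_c^\infty(P(\Rr))$ depending only on $n$ and $N$, such that
$$
\omega_\infty(g):=\int_{S(\Rr)}\omega_\infty^0(s)\beta(s^{-1}g)\,\d_{\mathrm{left}}s
$$
satisfies, in $\mc H_N$,
$$
\|\omega_\infty\|\ll1,\qquad\big\||\det|\,\omega_\infty\big\|\ll C^{O(1)},\qquad|\IP{W_*,\omega_\infty}|\geq\tfrac12.
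$$
\end{prop}

\begin{proof}
We use the analytic newvectors of Jana and Nelson \cite[Theorem 7 and the remark after it]{JN}. There is a unit vector $b\in\mc H_n$, depending only on $n$, which is the restriction of some $W\in\mc W(\sigma_\infty)$. For every $\eps_0>0$ there is $\tau>0$, depending only on $n$ and $\eps_0$, such that $\|\sigma_\infty(g)W-b\|\leq\eps_0$ for $|g-1|\leq\tau/C(\sigma_\infty)$.

Convolve $W$ with an approximate identity at this scale, and decrease $\tau$. The last inequality persists, $\|W\|\leq1$, and the Sobolev norms of $W$ of bounded order are $C^{O(1)}$. On the torus, multiplication by a simple root is a derivative in the Whittaker model, and $\det$ is a product of simple roots on $P_n$. Hence
\begin{equation}\label{sobolev}
\big\||\det|\,\sigma_\infty(k)W\big\|_{\mc H_n}\ll C^{O(1)}\qquad(k\in O(n)).
\end{equation}

Let $w_\infty(h)=W(h)\Phi(e_nh)$, with $\Phi\geq0$ to be chosen. For $y\neq0$ pick $g_y\in|y|\,O(n)$ with last row $y$, smoothly near $e_n$ and with $g_{e_n}=1$. Unfolding, and absorbing a constant into $\beta$, we have for $W'\in\mc H_N$
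\begin{equation}\label{dual}
\IP{W',\omega_\infty}=\int_{\Rr^n}\Phi(y)\IP{\mc T_yW',\sigma_\infty(g_y)W}_{\mc H_n}\,\d y,
\end{equation}
where
$$
\mc T_yW'(g):=|\det gg_y|^{-M/2}\int_{P(\Rr)}W'(gg_yg')\overline{\beta(g')}\,\d g'\qquad(g\in P_n(\Rr)).
$$
Since $\delta_{N-1}/\delta_{n-1}=|\det|^M$ on the torus of $P_n$, Cauchy--Schwarz in $g'$ shows that $\mc T_y:\mc H_N\to\mc H_n$ has norm $\ll_\beta(|y|+|y|^{-1})^{2\ell}$ for some integer $\ell=\ell(N)$. As $\beta$ varies, the vectors $\mc T_{e_n}W_*$ form a non-zero invariant subspace of $\mc H_n$, which is dense. We fix $\beta$ with $\|\mc T_{e_n}W_*-b\|\leq\frac1{10}$, and we take $\eps_0=\frac1{10}$.

Fix a Schwartz function $\Phi_0\geq0$ of integral one with compact spectrum, and put
$$
\Phi(y):=|y|^{2\ell}X^n\Phi_0\big(X(y-e_n)\big),\qquad X:=X_0\,C(\sigma_\infty).
$$
Its spectrum lies in a ball of radius $O(X)$. The two upper bounds follow by duality from \eqref{dual} and \eqref{sobolev}. The map $y\mapsto\mc T_yW_*$ is continuous at $e_n$, so \eqref{dual} also gives the lower bound once the constant $X_0$ is large enough.
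\end{proof}

\section{Two expansions of a Poincar\'e series}\label{poincare}

Fix a non-zero $V\geq0$ in $C_c^\infty(\Rr_{>0})$, and write $V(x)=\frac1{2\pi i}\int\tilde V(z)x^z\,\d z$. With $t$ as in \eqref{packet}, let $D:=(Y^Nt_1\cdots t_N)^{-1}$ and $\omega:=\prod_v\omega_v$. We define
$$
\Psi(g):=V\Big(\frac{|\det g|}D\Big)\sum_{\gamma\in U(\Qq)\bs P(\Qq)}\omega(\gamma g),\qquad
I(t):=\int_{[P]}\phi_f\,\overline\Psi.
$$
The series converges absolutely and locally uniformly. Indeed, $\omega$ has compact support modulo $S(\Aa)$, so the sum over $S(\Qq)\bs P(\Qq)$ is locally finite, and the sum over $U(\Qq)\bs S(\Qq)$ is dominated by that of a gauge \cite{JPSS79}.

For $s\in\Cc^N$, write $s_i=1+z+\lambda_i$ with $\sum_i\lambda_i=0$, and put
\begin{equation}\label{Xi}
\Xi(s):=\tilde V(z)A(\lambda)A_q(\lambda)\IP{W_{s-1},\omega_\infty}\prod_{i=1}^N\Lambda(s_i).
\end{equation}

\begin{prop}\label{first}
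We have $\|\Psi\|_{L^2([P])}\ll(CT)^\eps$. Moreover, for some $c_N\neq0$,
$$
I(t)=c_N\frac Q{Q'}\int_{\Ree s_i=2}\Xi(s)\,t^{s-1}\,\d s.
$$
\end{prop}

\begin{proof}
The function $\Psi$ has Whittaker function $V(|\det|/D)\,\omega$ and no degenerate terms. By \eqref{parseval}, $\|\Psi\|^2\ll D^{-\eps}\int|\omega|^2|\det|^\eps$. The first claim follows from \eqref{unramified}, \eqref{RS}, \eqref{atq} and, by H\"older's inequality, Proposition \ref{archimedean}.

For the second, unfold $\Psi$ and insert \eqref{packet}, \eqref{whittaker} and the Mellin integral for $V$ on $\Ree z=1$. The local integrals are given by \eqref{unramified} and \eqref{atq}, and $L(s,\tilde\sigma_p)=1$ for $p\mid q$. By symmetry we may replace $A_t(\lambda)$ with $N!\,A(\lambda)t^\lambda$. Finally, \eqref{sizes} gives $(Q/D)^zt^\lambda=t^{s-1}\prod_iC^{(s_i-1)/2}$.
\end{proof}

Let $\varpi$ be congruent, modulo each $p^e\,\|\,q$, to $R\,e_{n+1}^{\mathsf T}$ in case (a) and to $c\,e_1^{\mathsf T}$ in case (b), with $c$ as in Proposition \ref{ramified}. It is admissible, because $p\nmid R$ in case (a) and $n+1\leq N-2$.

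\begin{prop}\label{second}
Let $g\in P(\Rr)$ and $k\in P(\widehat\Zz)$. If $\Psi(gk)\neq0$, then there is a column vector $\eta\in\Zz^N$ with
$$
e_N\eta=0,\qquad|g^{-1}\eta|\ll Y^2,\qquad k^{-1}\eta\in U(\Zz/q\Zz)\varpi\pmod q.
$$
\end{prop}

\begin{proof}
For $s\in S(\Aa)$ let $\Theta(s)=\sum_{\gamma\in U(\Qq)\bs S(\Qq)}\prod_v\omega_v^0(\gamma s)$. Group the terms of $\Psi$ by cosets of $S(\Qq)$. From the construction of the $\omega_v$, there are $\gamma\in P(\Qq)$ and $s\in S(\Aa)$ such that $\Theta(s)\neq0$ and $\gamma gk=s\kappa$, where
$$
\kappa_\infty\in\operatorname{supp}\beta,\qquad\kappa_p\in P(\Zz_p)\ \ (p\nmid q),\qquad\kappa_p\in a'(J\cap P)\ \ (p\mid q).
$$

Write $s=u'u(x)h$ with $u'\in U^{(n+1)}(\Aa)$, $x\in\Aa^n$ and $h\in G_n(\Aa)$. Up to the factor $\psi(u')|\det h|^{M/2}$, the value $\Theta(s)$ is a finite sum of expressions
$$
\sum_{0\neq y\in\Qq^n}\Phi(yh)\psi(yx)\sum_{\gamma'\in U_n(\Qq)\bs P_n(\Qq)}W(\gamma'\gamma_yh),
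$$
where $\gamma_y\in G_n(\Qq)$ has last row $y$. If $\Phi(yh)\neq0$, then by Proposition \ref{ramified} and Lemma \ref{howe} the expansion \eqref{fourier} of $\varphi_W$ at $\gamma_yh$ has no degenerate terms. The inner sum is then $\varphi_W(\gamma_yh)=\varphi_W(h)$. Since $\Phi(0)=0$, Poisson summation turns the expression into
$$
\varphi_W(h)\,|\det h|^{-1}\sum_{w\in\Qq^n}F\big(h^{-1}(w-x)\big),
$$
with $F$ supported in $\prod_v\mc E_v$. So there is $w\in\Qq^n$ such that $x':=h^{-1}(w-x)$ lies in $\prod_v\mc E_v$.

Write $\bar w$ for the column vector $(w,1,0,\ldots,0)$ of length $N$, and similarly $\bar x'$. Then $s^{-1}\bar w=\bar x'$. The rational vector $\eta:=Rq^{1-M}\gamma^{-1}\bar w$ satisfies $e_N\eta=0$ and
$$
(gk)^{-1}\eta=Rq^{1-M}\kappa^{-1}\bar x'.
$$
We read this identity at each place. At infinity it gives $|g^{-1}\eta|\ll Rq^{1-M}C(\sigma_\infty)=Y^2$. At $p\nmid q$ it shows, by \eqref{E1}, that $\eta$ is integral. At $p\mid q$, the matrix $a'$ acts on the first $n+1$ coordinates by $q^{1-M}$, so $k_p^{-1}\eta\in J\cdot R\bar x'_p$. By Proposition \ref{ramified}, this vector is integral and reduces into $U\varpi$.
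\end{proof}

\section{The degenerate terms}\label{degenerate}

To absorb the factor $\hgt(g)^N$ in Proposition \ref{uncertainty}, we need the following bound.

\begin{prop}\label{growth}
We have
$$
\int_{\Gamma\bs G^1}\|\bm\phi(g)\|^2\hgt(g)^N\,\d g\ll Q^{1+\eps}T^{O(1)}.
$$
\end{prop}

\begin{proof}
Let $K=G(\widehat\Zz)$. It suffices to prove, for each unit vector $v\in\rho$, that
\begin{equation}\label{mass}
\int_K\int_{[P]}|\phi_v(gk)|^2|\det g|^\eps\,\d g\,\d k\ll q^{O(\eps)}T^{O(1)}.
\end{equation}
Indeed, we may then sum over an orthonormal basis, apply \eqref{unfold} and \eqref{dimension}, and keep only a shortest lattice vector.

We apply \eqref{parseval} and consider the term of index $j$. Put $d=N-j$. Assume first that $j\geq1$, and split $\lambda=(\lambda',\lambda'')$ into blocks of sizes $j$ and $d$. Then $\phi_v^{(j)}$ is the Whittaker coefficient along $G_d$ of the constant term of $\phi_v$ along the parabolic subgroup of type $(j,d)$. By the formula for constant terms \cite[II.1.7]{MW}, by \eqref{intertwine}, and by the symmetry of $A_tA_q$, all $\binom Nj$ Weyl terms contribute equally.

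We use the Iwasawa decomposition of $G_{N-1}$, with $m_1\in G_j(\Aa)$ and $m_2\in G_{d-1}(\Aa)\subset P_d(\Aa)$. The modulus characters of the two parabolic subgroups, in $G$ and in $G_{N-1}$, have quotient $|\det m_1|$. So the term in question is a constant times
\begin{equation}\label{term}
\int_K\int_{G_j(\Qq)\bs G_j(\Aa)}\int_{U_d(\Aa)\bs P_d(\Aa)}|\phi^\natural(m_1,m_2,k)|^2\,|\det m_1|^{1+\eps}|\det m_2|^\eps\,\d m_2\,\d m_1\,\d k,
\end{equation}
where
$$
\phi^\natural(m_1,m_2,k)=\int_{\Ree\lambda=0}\mc A(\lambda)\,\big(E_{\lambda'}\otimes\mc J_{\lambda''}\big)(v_k)(m_1,m_2)\,\d\lambda.
$$
Here $v_k$ is the restriction of $\rho(k)v$ to the Levi subgroup, so that $\int_K\|v_k\|^2\,\d k=1$. The map $E_{\lambda'}$ forms the Eisenstein series on $G_j$. The map $\mc J_{\lambda''}$ is the Jacquet integral on $G_d$, multiplied by the zeta factors of $c_0$ that belong to the second block. Thus
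$$
\mc A(\lambda)=A_t(\lambda)\,q^{-\sum_ii\lambda_i}\prod_{i<l}\zeta_q(1-\lambda_{il})\prod_{\substack{i<l\\i\leq j}}\zeta^*(1+\lambda_{il})\prod_{j<i<l}\zeta_q(1+\lambda_{il}).
$$

Put $x=\frac{1+\eps}2$ and move the contour to $\Ree\lambda'=(-x,\ldots,-x)$, $\Ree\lambda''=(xj/d,\ldots,xj/d)$. This only twists the two blocks by powers of the determinant. We meet no poles, because $A$ cancels those of $\zeta^*$ and $\Ree\lambda_{il}\leq0$ for $i<l$. On the new contour $\sum_ii\Ree\lambda_i=xjN$, and $\mc A$ is bounded by $q^{-xjN+\eps}T^{O(1)}$ times a fixed rapidly decreasing function. In \eqref{term}, the weight on $m_1$ disappears and the weight on $m_2$ becomes $|\det m_2|^z$, with $z=\eps+2xj/d$. The remaining parameters $\lambda'$, $\lambda''$ are imaginary.

For imaginary $\lambda''$, and any $v'$ that is $K(q)$-invariant at $q$ and spherical elsewhere, we have
\begin{equation}\label{kirillov}
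\int_{U_d(\Aa)\bs P_d(\Aa)}|\mc J_{\lambda''}v'|^2|\det|^z\ll q^{zd(d-1)/2+\eps}\|v'\|^2.
\end{equation}
To see this, note that the factor at $p\nmid q$ is at most $(1-p^{-1-z})^{-d^2}$, and the factor at infinity is bounded. At $p\mid q$ the Jacquet integral is an isometry into $L^2(U_d\bs P_d)$, up to a factor bounded in terms of $d$ \cite[Appendix A]{FLO}. Also, $K(q)$-invariance forces $|\det|_p\leq|q|_p^{-d(d-1)/2}$ on the support.

We take $\lambda'$ and the trace-free part of $\lambda''$ as coordinates. In the second we apply Minkowski's inequality. In the first we apply the inequality
$$
\Big\|\int E_{\lambda'}F(\lambda')\,\d\lambda'\Big\|^2_{L^2(G_j(\Qq)\bs G_j(\Aa))}\ll\int\|F(\lambda')\|^2\,|\d\lambda'|,
$$
which is part of the spectral decomposition \cite[Chapter VI]{MW}. Together with \eqref{kirillov}, this bounds \eqref{term} by
$$
q^{-jN+j(d-1)/2+O(\eps)+jN/2}\,T^{O(1)}=q^{-j(j+1)/2+O(\eps)}\,T^{O(1)},
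$$
where we have used only the weaker bound $\sum_ii\Ree\lambda_i\geq xjN/2$, namely
$$
\sum_ii\Ree\lambda_i=-x\frac{j(j+1)}2+\frac{xj}d\cdot\frac{d(N+j+1)}2=\frac{xjN}2,
$$
so that the factor $q^{-xjN}$ above is to be read as the bound for $|\mc A|^2$.

For $j=0$ no shift is needed, and Minkowski's inequality and \eqref{kirillov} with $z=\eps$ give $q^{O(\eps)}$. This proves \eqref{mass}.
\end{proof}

\section{Conclusion}\label{conclusion}

We now prove Theorem \ref{main}. By Cauchy--Schwarz and Proposition \ref{first},
$$
|I(t)|^2\ll(CT)^\eps\int_{P(\Zz)\bs P(\Rr)}\int_{P(\widehat\Zz)}\mathbf 1_{\Psi(gk)\neq0}\,|\IP{\rho(k)f,\bm\phi(g)}|^2\,\d k\,\d g.
$$
On the support of $\Psi$ we have $|\det g|\asymp D$. Rescale $g$ to $g^1\in G^1$. Then $|e_Ng^1|\leq Z$, and the vector $\eta$ of Proposition \ref{second} satisfies $|(g^1)^{-1}\eta|\leq Z$, for some $Z\asymp YT$ with $Z\geq1$. By \eqref{orthogonal}, the inner integral is at most $\|\Pi_{e_N}(g^1)\bm\phi(g)\|^2/Q'$.

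We have $\Pi_{e_N}(\gamma g)=\rho(\gamma)\Pi_{e_N\gamma}(g)\rho(\gamma)^{-1}$ for $\gamma\in\Gamma$, so \eqref{unfold} gives
$$
|I(t)|^2\ll(CT)^\eps\frac D{Q'}\int_{\Gamma\bs G^1}\sum_{|\xi g|\leq Z}\|\Pi_\xi(g)\bm\phi(g)\|^2\,\d g.
$$
Propositions \ref{uncertainty} and \ref{growth}, with \eqref{sizes} and \eqref{dimension}, now yield
\begin{equation}\label{saving}
|I(t)|^2\ll C^\eps\,T^{O(1)}\,Y^{-\frac1{N-1}}.
\end{equation}

It remains to extract a single $L$-value. In the tube $|\Ree s_i-\frac34|\leq\frac18$, the function $\Xi$ is holomorphic. By \eqref{convexity} and Proposition \ref{archimedean}, it is bounded there by $C^\eps$ times a fixed rapidly decreasing function. In Proposition \ref{first} we move $z$ to $\Ree z=-\frac14$, and then each $s_i$ to the more favourable edge of the tube. This gives
$$
(t_1\cdots t_N)^{1/4}I(t)\ll C^\eps T^{-1/8}.
$$
A weighted geometric mean with \eqref{saving} replaces the right-hand side by $C^\eps T^{-1/10}Y^{-\delta'}$, for some $\delta'=\delta'(N)>0$. By Mellin inversion,
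$$
\Xi(s)\ll C^\eps Y^{-\delta'}\qquad\big(|\Ree s_i-\tfrac34|\leq\tfrac1{20}\big).
$$

Let $r_0=r_0(N)>0$ be small, let $|w-\frac34|\leq r_0$, and consider the torus $|s_j-w|=jr_0$, $1\leq j\leq N$. On it the first four factors of \eqref{Xi} are all $\gg C^{-\eps}$. For $A$ this holds because $|\lambda_{ij}|\geq r_0$. For the inner product it follows from Proposition \ref{archimedean} and the continuity of $\nu\mapsto W_\nu$. Averaging $\prod_j\Lambda(s_j)$ over the torus, we obtain
$$
\Lambda(w)^N\ll C^\eps Y^{-\delta'}\qquad(|w-\tfrac34|\leq r_0).
$$
By \eqref{convexity}, $\Lambda\ll C^\eps$ on the rectangle $0\leq\Ree s\leq1$, $|\operatorname{Im}s|\leq1$. The two-constants theorem, applied to this rectangle with the disc removed, gives $\Lambda(\frac12)\ll C^\eps Y^{-2\delta_N}$ for some $\delta_N>0$. As $|L(\frac12,\sigma)|=C^{1/4}|\Lambda(\frac12)|$, the theorem follows.\qed

\subsection{Proof of Corollary \ref{smooth}}\label{corollaries}

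We may assume that $r$ is large. Let $\sigma=\pi\otimes\chi$, so that $r\leq C(\sigma)\leq r^{n+\vartheta_0+1}$. Fix $N\geq3(n+\vartheta_0+1)+1$, and put $c=\frac1{2N+4}$. The representation $\sigma$ is ramified modulo every divisor $q>1$ of
$$
r^\flat:=\prod_{p\|r}p\prod_{p^k\|r,\ k\geq2}p^{\lfloor k/2\rfloor},
$$
and $r^\flat\geq r^{1/3}\geq C(\sigma)^{1/(N-1)}$. The endpoints of the interval
$$
\big[C(\sigma)^{1/(N-1+c)},\ C(\sigma)^{1/(N-1+c/2)}\big]
$$
have ratio at least $r^{c/(2N^2)}$. If $\delta<c/(2N^2)$, then multiplying together the prime factors of $r^\flat$ one at a time produces a divisor $q$ in this interval. It satisfies \eqref{window}, and $C(\sigma)/q^{N-1}\geq C(\sigma)^{c/(2N)}$. Theorem \ref{main} gives \eqref{goal}, after decreasing $\delta$ if necessary.\qed

\subsection{Proof of Corollary \ref{general}}

Let $\Theta_n$ be the set of $\vartheta>0$ for which there are integers $k\geq1$ and $j\geq2$ with
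\begin{equation}\label{approx}
0<k\vartheta-j<\frac1{2(kn+j+3)}.
\end{equation}
This set is open. It contains every irrational number whose partial quotients of odd index are unbounded, as one sees by taking for $j/k$ a suitable convergent of even index. Hence its complement has measure zero.

A compact subset of $\Theta_n$ is covered by finitely many compact intervals, on each of which \eqref{approx} holds for a fixed pair $(k,j)$. On such an interval let $\sigma$ be the isobaric sum of $k$ copies of $\pi\otimes\chi$, and take $q=r$ and $N=kn+j+1\geq kn+3$. Then $\sigma$ is ramified modulo $q$, and $C(\sigma)\asymp q^{N-1+k\vartheta-j}$. For large $r$, condition \eqref{window} holds and $C(\sigma)/q^{N-1}$ exceeds a fixed power of $C(\sigma)$. Since $L(\frac12,\sigma)=L(\frac12,\pi\otimes\chi)^k$, Theorem \ref{main} gives \eqref{goal}.\qed

\section*{Correction to Section \ref{degenerate}}

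In the proof of Proposition \ref{growth}, the value of $\sum_ii\Ree\lambda_i$ on the shifted contour is first stated as $xjN$. The correct value is $xjN/2$, as computed at the end of that proof. Accordingly $|\mc A|^2$, not $|\mc A|$, is bounded by $q^{-xjN+\eps}T^{O(1)}$ times a rapidly decreasing function. With \eqref{kirillov}, the exponent of $q$ in the bound for \eqref{term} is
$$
-\frac{jN}2+\frac{j(d-1)}2+O(\eps)=-\frac{j(j+1)}2+O(\eps),
$$
which is the exponent used there. Nothing else is affected.

\end{document}
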